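\documentclass[reqno]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ep}{\epsilon}
\newcommand{\pt}{\partial_t}
\newcommand{\px}{\partial_x}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Klein-Gordon equation with a vanishing damping]{Soliton resolution for the one-dimensional nonlinear Klein-Gordon equation with a vanishing damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing Klein-Gordon equation
\begin{align*}
\pt^2u-\px^2u+b(t)\pt u+u-|u|^{p-1}u=0,\quad x\in\R,
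\end{align*}
where $p>2$ and the damping $b(t)$ tends to $0$ as $t\to\infty$. Burq, Raugel and Schlag \cite{BRS2} proved the soliton resolution for radial solutions when $b\sim t^{-a}$ with $a<\frac13$, or $a<\frac12$ if the equilibria are isolated. We first prove it on the line, with no assumption of symmetry or size, for a class of dampings which contains all powers $0<a<1$ and the scale-invariant damping $b=1/t$. Next we construct solutions with any number of solitary waves, and show that every pattern of signs occurs when $b=1/t$. Last, for $b=\mu t^{-a}$ with $0<a<1$, or with $a=1$ and $\mu>2$, we prove that the signs must alternate and determine the distances between the solitary waves up to $o(1)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}
This paper concerns the equation
\begin{align}\label{KG}\tag{VDKG}
\pt^2u-\px^2u+b(t)\pt u+u-f(u)=0,\quad t\geq1,\ x\in\R,
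\end{align}
where $u$ is real, $f(u)=|u|^{p-1}u$ and $p>2$. The damping $b\in C([1,\infty))$ is assumed to satisfy
\begin{align}\label{bass}
b(t)\geq\frac1t,\qquad \lim_{t\to\infty}b(t)=0,\qquad \int_1^\infty\frac{b(t)}{t}\,dt<\infty.
\end{align}
It need not be monotone or differentiable. Since only large times matter, the first inequality is needed only for large $t$. Thus $b=\mu t^{-a}$ is allowed if $0<a<1$ and $\mu>0$, or if $a=1$ and $\mu\geq1$.

We write $\vec u=(u,\pt u)$ and $\HH=H^1(\R)\times L^2(\R)$. A solution is called \textit{global} if $\vec u\in C([T_0,\infty),\HH)$ for some $T_0\geq1$. We denote by $\la\cdot,\cdot\ra$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\R)$. With $F(u)=|u|^{p+1}/(p+1)$, we set
\begin{align*}
J(u)=\frac12\|u\|_{H^1}^2-\int F(u),\qquad E(\vec u)=J(u)+\frac12\|\pt u\|^2.
\end{align*}
The energy and the momentum of a solution satisfy
\begin{align}\label{energy}
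\frac{d}{dt}E(\vec u)=-b\|\pt u\|^2,\qquad \frac{d}{dt}\la\pt u,\px u\ra=-b\la\pt u,\px u\ra.
\end{align}
The nonzero stationary solutions are the translates of $\pm Q$, where
\begin{align*}
Q(x)=c_Qe^{-x}\left(1+e^{-(p-1)x}\right)^{-\frac{2}{p-1}},\qquad c_Q=(2p+2)^{\frac1{p-1}}.
\end{align*}
The function $Q$ is even and $J(Q)>0$. We put $m=\|Q'\|^2$ and $\kappa=2c_Q^2$.

When $b$ is a positive constant, every global solution is asymptotic to a sum of translates of $\pm Q$ \cite{CMY}. We ask whether this remains true when $b(t)\to0$, so that the limiting equation is Hamiltonian.

\subsection{Main results}
Our first result answers this question.

\begin{theorem}\label{sr}
Assume \eqref{bass}, and let $\vec u$ be a global solution of \eqref{KG}. Then there are an integer $K\geq0$, signs $\sigma\in\{\pm1\}^K$ and functions $z_1,\dots,z_K$ such that
\begin{align}\label{res}
\begin{aligned}
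&\lim_{t\to\infty}\Big(\Big\|u(t)-\sum_{k=1}^K\sigma_kQ(\cdot-z_k(t))\Big\|_{H^1}+\|\pt u(t)\|\Big)=0,\\
&\lim_{t\to\infty}(z_{k+1}(t)-z_k(t))=\infty\quad\mbox{for }1\leq k\leq K-1.
\end{aligned}
\end{align}
Moreover $0\leq E(\vec u(t))-KJ(Q)\lesssim t^{-1}$.
\end{theorem}

\begin{remark}
The conclusion is false if $b\geq0$ is integrable. Indeed, a small nonzero solution satisfies $E\sim\|\vec u\|_{\HH}^2$ and $E'\geq-CbE$, so it stays small without tending to $0$. Hence the power $a=1$ cannot be improved. Among the dampings $\mu t^{-a}$, the only case that we leave undecided is $a=1$, $0<\mu<1$.
\end{remark}

Every $K$ occurs in \eqref{res}. At the endpoint $b=1/t$, so does every $\sigma$.

\begin{theorem}\label{existence}
Let $K\geq1$ and $\sigma\in\{\pm1\}^K$.
\begin{enumerate}
\item Assume \eqref{bass} and $\sigma_{k+1}=-\sigma_k$ for $1\leq k\leq K-1$. Then \eqref{KG} has a global solution satisfying \eqref{res}.
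\item Assume $b(t)=1/t$, and let $v\in\R^K$ satisfy $v_{k+1}-v_k>2$ for $1\leq k\leq K-1$. Then \eqref{KG} has a global solution satisfying \eqref{res} with $z_k(t)=v_k\log t$.
\end{enumerate}
\end{theorem}

A stronger damping excludes neighbors of the same sign, and it forces a universal law of separation.

\begin{theorem}\label{distance}
Let $b(t)=\mu t^{-a}$, where either $0<a<1$ and $\mu>0$, or $a=1$ and $\mu>2$. Set $\lambda=\mu$ in the first case and $\lambda=\mu-1$ in the second. If a global solution satisfies \eqref{res} with $K\geq1$, then $z_1+\dots+z_K$ has a finite limit, and for $1\leq k\leq K-1$ we have $\sigma_{k+1}=-\sigma_k$ and
\begin{align}\label{law}
z_{k+1}(t)-z_k(t)=(1+a)\log t-\log\frac{(1+a)\lambda m\,k(K-k)}{2\kappa}+o(1).
\end{align}
\end{theorem}

\begin{remark}
We do not determine the possible signs for $b=\mu/t$ with $1<\mu\leq2$.
\end{remark}

The proof of Theorem \ref{sr} starts from the scheme used by Ishizuka \cite{I1} for a constant damping and a delta potential. One shows that $u(t)$ is a Palais-Smale family as $t\to\infty$, decomposes it by concentration-compactness, and fixes the signs by the connectedness of the orbit. In \cite{I1}, the first step relies on the exponential decay of the linear flow and on $\pt u\in L^2_{t,x}$. Neither is available here.

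We obtain the first step by counting. Let $\delta(t)$ be the energy that remains to be dissipated after time $t$. An excursion away from the sums of solitary waves near time $t$ dissipates at least $c/t$, so it lowers $t\delta(t)$ by a fixed amount. Close to such sums, we show that $t\delta(t)$ is nonincreasing up to a small correction and integrable errors. Therefore there are only finitely many excursions. The estimate behind this is Proposition \ref{key}, in which the exact constant is needed to reach $b=1/t$.

\subsection{Previous results}
The soliton resolution conjecture predicts that global solutions of a nonlinear dispersive equation decompose into solitary waves and radiation. For the undamped Klein-Gordon equation, Nakanishi and Schlag \cite{NS} described the dynamics slightly above the ground state energy. Multi-solitary waves were constructed by C\^ote and Mu\~noz \cite{CM} and, with logarithmic distance, by Aryan \cite{A}.

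For a constant damping, Feireisl \cite{F} obtained the decomposition along sequences of times, and Burq, Raugel and Schlag \cite{BRS1} proved the convergence of radial solutions. C\^ote, Martel and Yuan \cite{CMY} proved the full resolution on the line, with alternating signs and distances $\log t+O(1)$. Their law corresponds to $a=0$ in \eqref{law}. Ishizuka \cite{I1} treated the line with a delta potential. For multi-solitary waves in higher dimensions, see \cite{CD,CMYZ,I2,I3,IN}.

The closest work on a vanishing damping is \cite{BRS2}. There, radial global solutions are shown to converge to an equilibrium when $b=2(1+t)^{-a}$ with $a<\frac13$, or with $a<\frac12$ if the equilibria are isolated. For nonincreasing and nonintegrable $b$, convergence is obtained along one sequence of times. The method is a \L ojasiewicz-Simon inequality at a single equilibrium, and it covers general nonlinearities in dimensions up to six. Related results for ordinary differential equations are in \cite{CEG,HJ}. To our knowledge, no resolution into several solitary waves for all large times was known for a damping which tends to $0$.

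We borrow several tools. The uniform bound follows Cazenave \cite{C} and \cite{CMY}. The correction of the momenta by a localized quadratic term is in the spirit of Jendrej, Kowalczyk and Lawrie \cite{JKL}, and we use the virial multiplier as in Kowalczyk, Martel and Mu\~noz \cite{KMM}. Excluding returns by an almost monotone quantity recalls the one-pass theorem of \cite{NS}. The constructions use the topological argument of \cite{CMM,CMY,CM}.

\section{Local well-posedness and uniform bound}

\subsection{The Cauchy problem}
The map $(u,v)\mapsto(0,f(u)-b(t)v)$ is Lipschitz on bounded subsets of $\HH$. By the standard theory \cite{CH}, \eqref{KG} is locally well-posed in $\HH$ in both directions of time, a solution continues as long as it is bounded, and $H^2\times H^1$ regularity persists. The differential identities below are computed for regular solutions. Their integrated forms pass to all solutions by continuous dependence.

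\subsection{Uniform bound on global solutions}

\begin{proposition}\label{bound}
Every global solution is bounded in $\HH$.
\end{proposition}

\begin{proof}
For $y=\|u\|^2$, the equation gives
\begin{align*}
y''=(p+3)\|\pt u\|^2+(p-1)\|u\|_{H^1}^2-2(p+1)E(\vec u)-by'.
\end{align*}
Take $T$ with $b\leq\frac12$ on $[T,\infty)$. Since $|y'|\leq\|\vec u\|_{\HH}^2$ and $E$ is nonincreasing, there is $A>0$ such that for $t\geq T$
\begin{align}\label{ypp}
y''\geq\frac92\|\pt u\|^2+\frac12\|u\|_{H^1}^2-A\geq\frac12|y'|-A.
\end{align}
In particular $y'\geq\min(y'(T),-2A)$. Suppose that $y'>2A$ at some time. Then $y\to\infty$, and \eqref{ypp} yields $yy''\geq\frac98(y')^2$ for large $t$. So $y^{-1/8}$ is positive and concave on a half-line and tends to $0$, which is impossible.

Thus $y'$ is bounded, and \eqref{ypp} gives $\int_t^{t+1}\|\vec u\|_{\HH}^2\lesssim1$. The Sobolev embedding on the strip $(t,t+1)\times\R$ gives $\int_t^{t+1}\|u\|_{L^{2p}}^{2p}\lesssim1$. Since
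\begin{align*}
\frac{d}{dt}\|\vec u\|_{\HH}^2\leq\|u\|_{L^{2p}}^{2p}+\|\pt u\|^2,
\end{align*}
we get $\|\vec u(t+1)\|_{\HH}^2\leq\|\vec u(s)\|_{\HH}^2+C$ for $s\in[t,t+1]$. Averaging in $s$ proves the claim.
\end{proof}

\section{Soliton resolution along sequences of times}

In this section $\vec u$ is a global solution, and constants may depend on it. With $J'(u)=-\px^2u+u-f(u)$, we define the continuous function
\begin{align*}
h(t)=\left(\|\pt u(t)\|^2+\|J'(u(t))\|_{H^{-1}}^2\right)^{\frac12}.
\end{align*}

\begin{lemma}\label{obs}
There are $C_0,c_0>0$ such that
\begin{align}
h(s)&\leq C_0h(t)&&\mbox{if }|t-s|\leq1,\label{h1}\\
c_0\int_s^th^2&\leq\int_s^t\|\pt u\|^2&&\mbox{if }t\geq s+1.\label{h2}
\end{align}
Moreover $\liminf_{t\to\infty}h(t)=0$.
\end{lemma}

\begin{proof}
The pair $w=(w_1,w_2)=(\pt u,-J'(u))$ solves
\begin{align*}
\pt w_1=w_2-bw_1,\qquad \pt w_2=\px^2w_1-w_1+f'(u)w_1.
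\end{align*}
The free Klein-Gordon group $U$ is unitary on $L^2\times H^{-1}$, and $b$ and $f'(u)$ are bounded. Hence
\begin{align}\label{duh}
\|w(s)-U(s-t)w(t)\|_{L^2\times H^{-1}}\lesssim\Big|\int_t^s\|\pt u\|\Big|.
\end{align}
Gronwall's inequality gives \eqref{h1}.

If $I$ is an interval of length $1$, $\omega\geq1$ and $A,B\in\mathbb C$, then
\begin{align*}
\int_I|A\cos\omega\tau+B\sin\omega\tau|^2d\tau\geq\frac{1-\sin1}{2}(|A|^2+|B|^2).
\end{align*}
By Plancherel's theorem, $h(t)$ is controlled by the $L^2(I\times\R)$ norm of the first component of $U(\cdot-t)w(t)$. Together with \eqref{duh}, this gives $h(t)^2\lesssim\int_I\|\pt u\|^2$ for $t\in I$. We obtain \eqref{h2} by covering $[s,t]$ with unit subintervals which overlap at most twice.

Finally, $\int^\infty t^{-1}\|\pt u\|^2dt<\infty$ by \eqref{bass}, \eqref{energy} and Proposition \ref{bound}. Hence $\liminf_{n\to\infty}\int_n^{n+1}\|\pt u\|^2=0$, and the last assertion follows from \eqref{h2}.
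\end{proof}

We use the following consequence of the concentration-compactness principle of Lions \cite{L}; see \cite{CMY,F} or \cite[Proposition 3.1]{I1}.

\begin{proposition}\label{PS}
Let $(u_n)$ be bounded in $H^1$, with $J'(u_n)\to0$ in $H^{-1}$. Along a subsequence, there are $K\geq0$, $\sigma\in\{\pm1\}^K$ and points $z_{k,n}$ such that $z_{k+1,n}-z_{k,n}\to\infty$ and
\begin{align*}
\Big\|u_n-\sum_{k=1}^K\sigma_kQ(\cdot-z_{k,n})\Big\|_{H^1}\to0.
\end{align*}
In particular $J(u_n)\to KJ(Q)$ along this subsequence.
\end{proposition}

For $\sigma\in\{\pm1\}^K$ and $\rho>0$, let $\NN_\rho(\sigma)$ be the open set of all $(\varphi_1,\varphi_2)\in\HH$ such that, for some $z\in\R^K$,
\begin{align*}
\Big\|\varphi_1-\sum_{k=1}^K\sigma_kQ(\cdot-z_k)\Big\|_{H^1}+\|\varphi_2\|<\rho,\qquad \min_k(z_{k+1}-z_k)>\frac1\rho.
\end{align*}
An empty sum is $0$ and an empty minimum is $\infty$. For small $\rho$, the norm $\|\varphi_1\|$ determines $K$, and the successive bumps of $\varphi_1$ determine $\sigma$. In particular, for given $K$ and small $\rho$, these sets are pairwise disjoint.

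\begin{lemma}\label{near}
There is an integer $K\geq0$ such that $E(\vec u(t))$ decreases to $KJ(Q)$. For every $\rho>0$ there are $h_0>0$ and $T_1$ such that, if $t\geq T_1$ and $h(t)\leq h_0$, then $\vec u(t)\in\NN_\rho(\sigma)$ for some $\sigma\in\{\pm1\}^K$.
\end{lemma}

\begin{proof}
Proposition \ref{PS} applies to $u(t_n)$ whenever $t_n\to\infty$ and $h(t_n)\to0$. Such sequences exist by Lemma \ref{obs}. Each of them yields the same $K$, because $KJ(Q)=\lim_{t\to\infty}E(\vec u(t))$. If the second assertion failed, one such sequence would contradict Proposition \ref{PS}.
\end{proof}

\section{Dynamics close to sums of solitary waves}

We fix $K\geq0$ and $\sigma\in\{\pm1\}^K$. In this section constants depend only on $p$ and $K$.

\subsection{Basic properties of the ground state and of the interaction}
The operator $-\px^2+1-f'(Q)$ has kernel $\R Q'$ and exactly one negative eigenvalue $-\nu^2$, with $\nu>0$. The corresponding normalized eigenfunction $\phi$ is a multiple of $Q^{(p+1)/2}$. The operator is coercive in $H^1$ on the functions orthogonal to $Q'$ and $\phi$; see \cite{CGNT}. Note that $|Q'|+|Q''|+|\phi|+|\phi'|\lesssim Q\sim e^{-|x|}$.

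For $z\in\R^K$ we set
\begin{gather*}
Q_k=\sigma_kQ(\cdot-z_k),\quad \phi_k=\phi(\cdot-z_k),\quad R=\sum_kQ_k,\\
G=f(R)-\sum_kf(Q_k)=-J'(R),\quad \LL=-\px^2+1-f'(R).
\end{gather*}
For $1\leq k\leq K-1$ we set
\begin{align*}
r_k=z_{k+1}-z_k,\quad I_k=-\kappa\sigma_k\sigma_{k+1}e^{-r_k},\quad r=\min_kr_k,\quad q=\sum_ke^{-r_k},
\end{align*}
and we put $I_0=I_K=0$.

\begin{lemma}\label{inter}
If $r$ is large, then for $j\neq k$
\begin{gather}
\|Q_jQ_k\|_{L^1\cap L^2}\lesssim q^{\frac34},\qquad\|G\|_{L^1\cap L^2}\lesssim q,\label{i1}\\
\la G,\px Q_k\ra=I_k-I_{k-1}+O(q^{\frac32}),\label{i2}\\
J(R)=KJ(Q)+\sum_kI_k+O(q^{\frac32}).\label{i3}
\end{gather}
If moreover $\ep\in H^1$ is orthogonal to every $\px Q_k$, then
\begin{align}\label{i4}
\la\LL\ep,\ep\ra\geq c\|\ep\|_{H^1}^2-C\sum_k\la\ep,\phi_k\ra^2.
\end{align}
\end{lemma}

\begin{proof}
These estimates are standard (see \cite{CMY}), and we recall the argument. The first one follows from $Q\sim e^{-|x|}$.

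Let $\Omega_k$ be the set of points whose nearest center is $z_k$, and let $g=\sum_{j\neq k}|Q_j|$. We have $|Q_k|g\lesssim q$ on $\R$. On $\Omega_k$ we have $g\lesssim|Q_k|$, hence $g\lesssim q^{1/2}$ and
\begin{align*}
G=f'(Q_k)\sum_{j\neq k}Q_j+O(|Q_k|^{p-2}g^2),\qquad |G|\lesssim q|Q_k|^{p-2}.
\end{align*}
This proves \eqref{i1}. Since $|Q_k|\lesssim q^{1/2}$ outside $\Omega_k$, it also gives
\begin{align*}
\la G,\px Q_k\ra=-\sum_{j\neq k}\la f(Q_k),\px Q_j\ra+O(q^{\frac32}).
\end{align*}
Now $|Q'(x)+c_Qe^{-x}|\lesssim e^{-2x}$ on $\R$, the function $Q^pe^{-2x}$ is integrable, and $\int Q^pe^{-x}=\int(Q-Q'')e^{-x}=2c_Q$. Therefore
\begin{align*}
-\la f(Q_k),\px Q_j\ra=\operatorname{sgn}(k-j)\,\kappa\sigma_j\sigma_ke^{-|z_k-z_j|}+O(q^2),
\end{align*}
which yields \eqref{i2}.

Since $\partial_{z_k}J(R)=\la G,\px Q_k\ra$, we get \eqref{i3} by integrating \eqref{i2} along the path $(z_k+ks)_k$, $0\leq s<\infty$. Finally, \eqref{i4} follows from the case $K=1$ by a partition $\sum_k\chi_k^2=1$ with $\chi_k=1$ for $|x-z_k|\leq r/3$ and $|\chi_k'|\lesssim1/r$. The localization error is $O(r^{-1}\|\ep\|_{H^1}^2)$.
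\end{proof}

\subsection{Modulation of the centers}
Let $\rho$ be small, and let $\vec u$ be a solution which lies in $\NN_\rho(\sigma)$ on some time interval. By the implicit function theorem, there is a unique decomposition
\begin{align}\label{orth}
u=R+\ep,\qquad\la\ep,\px Q_k\ra=0\quad(1\leq k\leq K)
\end{align}
with $\ep$ and $q$ small. It satisfies
\begin{align*}
\Lambda:=\|\ep\|_{H^1}^2+\|\pt u\|^2+q\lesssim\rho^2.
\end{align*}
The centers depend continuously on $u$, and they are $C^1$ in time because $u\in C^1_tL^2$. We define
\begin{gather*}
\alpha_k=\la\ep,\phi_k\ra,\quad\beta_k=\la\pt u,\phi_k\ra,\quad\xi_\pm=\beta\pm\nu\alpha\in\R^K,\\
\delta=E(\vec u)-KJ(Q),\qquad N=f(R+\ep)-f(R)-f'(R)\ep.
\end{gather*}
Then $|N|\lesssim\ep^2$ and
\begin{align}\label{eqs}
\begin{gathered}
\pt\ep=\pt u+\sum_kz_k'\px Q_k,\\
\pt^2u+b\pt u=-J'(u),\qquad J'(u)=\LL\ep-G-N.
\end{gathered}
\end{align}
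Since $f'$ is locally Lipschitz, \eqref{i1} gives
\begin{align}\label{almost}
\|\LL\px Q_k\|+\|\LL\phi_k+\nu^2\phi_k\|\lesssim q^{\frac34}.
\end{align}

\begin{lemma}\label{mod}
We have $|z'|\lesssim\|\pt u\|$ and
\begin{gather}
mz_k'=-\la\pt u,\px Q_k\ra+O(\Lambda),\label{m1}\\
\alpha'=\beta+O(\Lambda),\qquad\beta'+b\beta=\nu^2\alpha+O(\Lambda),\label{m2}\\
\xi_\pm'=\pm\nu\xi_\pm+O(\Lambda+b|\beta|),\label{m3}\\
\delta=\frac12\|\pt u\|^2+\frac12\la\LL\ep,\ep\ra+\sum_kI_k+O(\Lambda^{\frac54}),\label{m4}\\
\Lambda\lesssim\max(\delta,0)+|\alpha|^2+q.\label{m5}
\end{gather}
If the signs alternate, the term $q$ can be omitted from the right side of \eqref{m5}.
\end{lemma}

\begin{proof}
Differentiating \eqref{orth}, we find
\begin{align*}
\la\pt u,\px Q_k\ra+\sum_jz_j'\la\px Q_j,\px Q_k\ra-z_k'\la\ep,\px^2Q_k\ra=0.
\end{align*}
The matrix of this system for $z'$ is $m\operatorname{Id}+O(\Lambda^{1/2})$. This gives the bound on $z'$ and \eqref{m1}.

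We get \eqref{m2} from \eqref{eqs}, \eqref{i1}, \eqref{almost} and $\la Q',\phi\ra=0$, and \eqref{m3} follows. Taylor's formula gives
\begin{align*}
J(u)=J(R)-\la G,\ep\ra+\frac12\la\LL\ep,\ep\ra+O(\Lambda^{\frac32}),
\end{align*}
so \eqref{m4} follows from \eqref{i1} and \eqref{i3}. Combining \eqref{m4} with \eqref{i4} proves \eqref{m5}. For alternating signs we use in addition $\sum_kI_k=\kappa q$.
\end{proof}

\subsection{Estimates of the momenta}
Fix a smooth nondecreasing $\psi$ with $\psi=0$ on $(-\infty,\frac13]$ and $\psi=1$ on $[\frac23,\infty)$. Let $\psi_0=1$, $\psi_K=0$, and $\psi_k=\psi((x-z_k)/r_k)$ for $1\leq k\leq K-1$. For $K\geq1$ and $0\leq k\leq K$ we define
\begin{align*}
A_k=\psi_k\px+\frac12(\px\psi_k),\qquad Z_k=\sum_{j>k}\px Q_j,\qquad\Pi_k=-\la\pt u,Z_k+A_k\ep\ra.
\end{align*}
Thus $\Pi_k$ measures the momentum to the right of the $k$-th gap, and $\Pi_0=-\la\pt u,\px u\ra$.

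\begin{lemma}\label{mom}
We have $|\Pi_k|\lesssim\|\pt u\|$ and
\begin{align}
\Pi_k&=m\sum_{j>k}z_j'+O(\Lambda),\label{p1}\\
\Pi_k'+b\Pi_k&=I_k+B_k+O(\Lambda^{\frac54}),\label{p2}
\end{align}
where $B_k=\int(\px\psi_k)(\px\ep)^2-\frac14\int(\px^3\psi_k)\ep^2$ satisfies
\begin{align}\label{p3}
-Cr^{-3}\|\ep\|^2\leq B_k\leq Cr^{-1}\|\ep\|_{H^1}^2.
\end{align}
\end{lemma}

\begin{proof}
The first bound and \eqref{p3} follow from the definitions, and \eqref{p1} follows from \eqref{m1}. Since $A_k$ is antisymmetric, \eqref{eqs} gives
\begin{align*}
\Pi_k'+b\Pi_k&=\la J'(u),Z_k+A_k\ep\ra-\la\pt u,(\pt A_k)\ep\ra\\
&\quad-\sum_jz_j'\la\pt u,A_k\px Q_j-\mathbf 1_{j>k}\px^2Q_j\ra.
\end{align*}
We have $\|(\pt A_k)\ep\|\lesssim|z'|\|\ep\|_{H^1}$ and $\|A_k\px Q_j-\mathbf 1_{j>k}\px^2Q_j\|\lesssim q^{1/3}$. So the last two terms are $O(\Lambda^{4/3})$. By \eqref{i2} and \eqref{almost},
\begin{align}\label{p4}
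\la J'(u),Z_k\ra=I_k-\la N,Z_k\ra+O(\Lambda^{\frac54}).
\end{align}

Next, put $D=f(R+\ep)-f(R)$ and $H=F(R+\ep)-F(R)-f(R)\ep$. Then $J'(u)=-\px^2\ep+\ep-D-G$ and $\px H=D\px\ep+N\px R$. Integration by parts yields
\begin{align}\label{p5}
\la J'(u),A_k\ep\ra=B_k+\la N,\psi_k\px R\ra+\int(\px\psi_k)\Big(H-\frac12D\ep\Big)-\la G,A_k\ep\ra.
\end{align}
Here $|H|+|D\ep|\lesssim(|R|+|\ep|)\ep^2$, and $|R|\lesssim q^{1/3}$ on the support of $\px\psi_k$. Hence the last two terms of \eqref{p5} are $O(\Lambda^{4/3})$.

Finally $\|\psi_k\px R-Z_k\|_{L^\infty}\lesssim q^{1/3}$, so the terms containing $N$ in \eqref{p4} and \eqref{p5} cancel up to $O(\Lambda^{4/3})$. This proves \eqref{p2}.
\end{proof}

\subsection{Energy estimates}
Let $\mathcal K$ be the set of $k\in\{1,\dots,K-1\}$ with $\sigma_{k+1}=-\sigma_k$. We define
\begin{align*}
S=\frac12\la\pt u,\ep\ra-\frac12\alpha\cdot\beta,\qquad V=S-2\sum_{k\in\mathcal K}\Pi_k.
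\end{align*}

\begin{proposition}\label{key}
Let $\rho$ be small enough. Then $|V|\lesssim\|\pt u\|$, and whenever $\delta\geq0$ we have
\begin{align}\label{keyes}
V'+bV+\delta+c(|\alpha|^2+q)\leq\|\pt u\|^2+C\delta|\log\delta|^{-3}.
\end{align}
Here $|\log\delta|^{-3}$ is read as $0$ when $\delta=0$.
\end{proposition}

\begin{proof}
The bound on $V$ follows from Lemma \ref{mom}. By \eqref{eqs}, \eqref{m1} and \eqref{m2},
\begin{align*}
2(S'+bS)=\|\pt u\|^2-m|z'|^2-\la\LL\ep,\ep\ra-|\beta|^2-\nu^2|\alpha|^2+O(\Lambda^{\frac32}).
\end{align*}
When we add \eqref{m4} to $S'+bS$, the term $\la\LL\ep,\ep\ra$ cancels. Thus
\begin{align*}
S'+bS+\delta\leq\|\pt u\|^2-\frac{\nu^2}2|\alpha|^2+\sum_kI_k+C\Lambda^{\frac54}.
\end{align*}
By the choice of $\mathcal K$, we have $\sum_kI_k-2\sum_{k\in\mathcal K}I_k=-\kappa q$. So \eqref{p2} and the lower bound in \eqref{p3} give
\begin{align*}
V'+bV+\delta+\frac{\nu^2}2|\alpha|^2+\kappa q\leq\|\pt u\|^2+C(r^{-3}+\Lambda^{\frac14})\Lambda.
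\end{align*}
If $\delta\leq|\alpha|^2+q$, then by \eqref{m5} the last term is absorbed in the left side for small $\rho$. Otherwise $\Lambda\lesssim\delta$ and $e^{-r}\leq q\leq\delta$, so the last term is $O(\delta|\log\delta|^{-3})$.
\end{proof}

\section{Soliton resolution}

\begin{proof}[Proof of Theorem \ref{sr}]
Let $K$ be given by Lemma \ref{near}, so that $\delta(t)=E(\vec u(t))-KJ(Q)$ decreases to $0$. Fix $\rho$ so small that the sets $\NN_\rho(\sigma)$, $\sigma\in\{\pm1\}^K$, are disjoint and Proposition \ref{key} applies in each of them.

\textit{Step 1: close to solitary waves.}
Suppose that $\vec u\in\NN_\rho(\sigma)$ on an interval of large times. By \eqref{energy} and \eqref{keyes},
\begin{align*}
(t\delta+V)'\leq-(tb-1)\|\pt u\|^2+Cb\|\pt u\|-c(|\alpha|^2+q)+C\delta|\log\delta|^{-3}.
\end{align*}
We write $b=(tb-1)/t+1/t$, where $tb-1\geq0$. Young's inequality gives
\begin{align*}
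Cb\|\pt u\|\leq(tb-1)\|\pt u\|^2+\frac{\Lambda}{(\log t)^3}+C'\Big(\frac bt+\frac{(\log t)^3}{t^2}\Big).
\end{align*}
Using \eqref{m5}, we obtain for large $t$
\begin{align}\label{good}
(t\delta+V)'\leq\omega\delta+g,\qquad\omega=C\left(|\log\delta|^{-3}+(\log t)^{-3}\right).
\end{align}
Here $g=C'(b/t+(\log t)^3/t^2)$ is integrable by \eqref{bass}. The functions $\omega$ and $g$ are defined for all large $t$ and do not depend on $\sigma$.

\textit{Step 2: excursions.}
We claim that $h(t)\to0$. Suppose not. Take $h_0$ and $T_1$ as in Lemma \ref{near}, with $0<h_0<\limsup_{t\to\infty}h(t)$. Let $0<h_1<h_0/C_0$ be a small number, fixed in Step 3. By Lemma \ref{obs}, there is a large $T\geq T_1$ such that
\begin{align*}
h(T)<h_1,\qquad\delta(T)\leq\frac{c_0}2h_1^2.
\end{align*}
We call an \textit{excursion} a connected component $(s,s')$ of $\{t>T:h(t)>h_1\}$ which contains a time $t_*$ with $h(t_*)>h_0$. Each excursion is bounded because $\liminf h=0$, and $h(s)=h(s')=h_1$. By \eqref{h1} it contains $[t_*-1,t_*+1]$, where $h>h_0/C_0$. Hence a bounded interval meets only finitely many excursions. Their total number is infinite, since $\limsup h>h_0$.

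On an excursion we have $(t\delta)'\leq\delta-\|\pt u\|^2$ and $\delta\leq\frac{c_0}2h^2$. By \eqref{h2},
\begin{align*}
t\delta(t)\leq s\delta(s)-\frac{c_0}2\int_s^th^2\qquad\mbox{for }s+1\leq t\leq s'.
\end{align*}
Setting $2c_1=c_0h_0^2/C_0^2$, we deduce
\begin{align}\label{bad}
s'\delta(s')\leq s\delta(s)-2c_1,\qquad t\delta(t)\leq s\delta(s)+\delta(T)\quad\mbox{for }s\leq t\leq s'.
\end{align}

\textit{Step 3: counting.}
Before the first excursion, and between two consecutive ones, we have $h\leq h_0$. By Lemma \ref{near} and connectedness, $\vec u$ stays in a single $\NN_\rho(\sigma)$ on each such closed interval. There \eqref{good} holds and $|V|\leq Ch$.

We choose $h_1$ so that $2Ch_1\leq c_1$. Then the values of $V$ at the two ends of an excursion contribute at most $c_1$. Let $n(t)$ be the number of excursions completed by time $t$. Summing \eqref{good} and \eqref{bad}, we find
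\begin{align}\label{count}
t\delta(t)+c_1n(t)\leq C+\int_T^t\omega(\tau)\delta(\tau)\,d\tau\qquad\mbox{for all }t\geq T.
\end{align}
Since $\omega\to0$, Gronwall's inequality gives $t\delta(t)\lesssim t^{1/2}$. Consequently $\omega\lesssim(\log t)^{-3}$, and $\omega/t$ is integrable. A second application of Gronwall's inequality shows that $t\delta$ is bounded. Then the right side of \eqref{count} is bounded, which contradicts $n(t)\to\infty$. Hence $h(t)\to0$.

\textit{Step 4: conclusion.}
By Lemma \ref{near}, for every $\rho'\leq\rho$ the solution eventually lies in the disjoint union of the open sets $\NN_{\rho'}(\sigma)$. Its orbit is connected, so $\sigma$ is eventually constant, and it does not depend on $\rho'$. Therefore the decomposition \eqref{orth} holds for large $t$ with $\Lambda\to0$, which is \eqref{res}.

Now \eqref{good} holds for all large $t$. It gives \eqref{count} with $n=0$, and thus $\delta\lesssim t^{-1}$ as in Step 3.
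\end{proof}

\section{Construction of multi-solitary waves}

\subsection{Choice of the data}
For large $r$, the Gram matrix of the functions $\px Q_k$ and $\phi_k$ differs by $O(q^{3/4})$ from a diagonal matrix with entries $m$ and $1$. Hence, given $\zeta,\xi_+,\xi_-\in\R^K$, there are unique $\ep$ and $w$ in their span such that
\begin{align*}
\la\ep,\px Q_k\ra=0,\qquad\la w,\px Q_k\ra=-m\zeta_k,\qquad\la w\pm\nu\ep,\phi_k\ra=\xi_{\pm,k}.
\end{align*}
We write $\Psi(z,\zeta,\xi_+,\xi_-)=(R+\ep,w)$. This map is continuous, and
\begin{align}\label{data}
\|\ep\|_{H^1}+\Big\|w+\sum_k\zeta_k\px Q_k\Big\|\lesssim|\xi_+|+|\xi_-|+q^{\frac34}|\zeta|.
\end{align}

\subsection{Proof of Theorem \ref{existence}}
We fix a small $\rho$ as in Section 4.

\begin{proof}[Proof of (1)]
Let $\eta>0$ be small. Take $z$ with $q\leq\eta^2$, and $T$ such that $b\leq\eta$ on $[T,\infty)$. For $\xi\in\R^K$ with $|\xi|\leq\eta$, consider the solution with $\vec u(T)=\Psi(z,0,\xi,0)$. Let $T^*(\xi)$ be the supremum of the times up to which it exists, lies in $\NN_\rho(\sigma)$ and satisfies $|\xi_\pm|\leq\eta$.

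Up to $T^*$ we have $\delta\leq\delta(T)\lesssim\eta^2$. As the signs alternate, Lemma \ref{mod} gives
\begin{align*}
\Lambda\lesssim\eta^2,\qquad\xi_\pm'=\pm\nu\xi_\pm+O(\eta^2).
\end{align*}
For small $\eta$, it follows that $\vec u\in\NN_{\rho/2}(\sigma)$ and $|\xi_-|\lesssim\eta^2$. So if $T^*<\infty$, then $|\xi_+|=\eta$ and $(|\xi_+|^2)'>0$ at $T^*$. This transversality shows that $T^*$ is continuous where it is finite, and that $T^*=T$ if $|\xi|=\eta$.

If $T^*$ were always finite, $\xi\mapsto\xi_+(T^*(\xi))$ would retract a closed ball onto its boundary. Therefore one of these solutions is global and stays in $\NN_\rho(\sigma)$. It satisfies \eqref{res} by Theorem \ref{sr}, and staying in $\NN_\rho(\sigma)$ forces the number and the signs to be $K$ and $\sigma$.
\end{proof}

\begin{proof}[Proof of (2)]
Fix $\theta\in(1,\frac54]$ with $v_{k+1}-v_k\geq2\theta$ for all $k$. Let $T$ be large and $n>T$. For $|\xi|\leq n^{-\theta}$ we solve \eqref{KG} backward from
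\begin{align*}
\vec u(n)=\Psi(v\log n,v/n,0,\xi).
\end{align*}
Let $[T^*,n]\subset[T,n]$ be the largest interval on which \eqref{orth} holds with
\begin{align}\label{boot}
|z-v\log t|\leq1,\qquad\Lambda\leq(m|v|^2+1)t^{-2},\qquad|\xi_\pm|\leq t^{-\theta}.
\end{align}
On this interval $q+|\alpha|^2+\Lambda^{5/4}\lesssim t^{-2\theta}$. Here and below, constants are independent of $n$, $\xi$ and $T$.

Put $P_k=\Pi_{k-1}-\Pi_k$ and $\mathcal E=\delta-|P|^2/(2m)$. By Lemma \ref{mom},
\begin{align}\label{Pes}
P=mz'+O(t^{-2}),\qquad P'+\frac Pt=O\left(t^{-2\theta}+r^{-1}\|\ep\|_{H^1}^2\right),
\end{align}
and $|P|\lesssim t^{-1}$. Since $\la\pt\ep,\px Q_k\ra=O(\Lambda)$ by \eqref{orth}, we get from \eqref{eqs}
\begin{align}\label{split}
\|\pt u\|^2=\frac{|P|^2}m+\|\pt\ep\|^2+O(t^{-2\theta}).
\end{align}
Hence \eqref{m4} and \eqref{i4} give
\begin{align*}
\mathcal E&=\frac12\|\pt\ep\|^2+\frac12\la\LL\ep,\ep\ra+O(t^{-2\theta})\\
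&\geq\frac12\|\pt\ep\|^2+c\|\ep\|_{H^1}^2-Ct^{-2\theta}.
\end{align*}
By \eqref{energy}, \eqref{Pes} and \eqref{split}, we have for large $T$
\begin{align*}
-t\mathcal E'\leq\|\pt\ep\|^2+Cr^{-1}\|\ep\|_{H^1}^2+Ct^{-2\theta}\leq2\mathcal E+C't^{-2\theta}.
\end{align*}
Thus $(t^2\mathcal E)'\geq-C't^{1-2\theta}$. By \eqref{data} and \eqref{m1}, $|\mathcal E(n)|\lesssim n^{-2\theta}$ and $nP(n)=mv+O(n^{-1})$. We integrate from $t$ to $n$, first for $\mathcal E$ and then twice in \eqref{Pes}. Since $\theta>1$, we obtain
\begin{align}\label{unif}
\|\ep\|_{H^1}+\|\pt\ep\|\lesssim t^{-\theta},\qquad|tP-mv|+|z-v\log t|\lesssim t^{2-2\theta}.
\end{align}
Also $\xi_\pm'=\pm\nu\xi_\pm+O(t^{-2})$ and $\xi_+(n)=0$, so $|\xi_+|\lesssim t^{-2}$.

For large $T$, these estimates and \eqref{split} strictly improve every bound in \eqref{boot} except the one on $\xi_-$. When $|\xi_-|=t^{-\theta}$, we have
\begin{align*}
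(t^{2\theta}|\xi_-|^2)'=-2\nu+O(t^{\theta-2})<0.
\end{align*}
If $T^*>T$ for all $\xi$, then as in (1) the map $n^\theta\xi\mapsto(T^*)^\theta\xi_-(T^*)$ retracts the unit ball onto its boundary. So some choice of $\xi$ gives a solution $\vec u_n$ on $[T,n]$ with
\begin{align}\label{final}
\Big\|u_n(t)-\sum_k\sigma_kQ(\cdot-v_k\log t)\Big\|_{H^1}+\|\pt u_n(t)\|\lesssim t^{2-2\theta}.
\end{align}

The uniform bound in $\HH$ makes $(u_n)$ equicontinuous in $(t,x)$. A subsequence converges locally uniformly to a distributional solution $u$ on $(T,\infty)\times\R$, which satisfies \eqref{final} by weak lower semicontinuity. Since $f(u)-b\pt u\in L^\infty_tL^2$, the linear theory gives $\vec u\in C([T,\infty),\HH)$. This is the desired solution.
\end{proof}

\section{Signs and distances of the solitary waves}

In this section $b$ and $\vec u$ are as in Theorem \ref{distance}, $t$ is large, and constants may depend on both. The centers in \eqref{res} are determined up to $o(1)$, so we may use those of \eqref{orth}. We have $\Lambda\to0$ and $\delta\geq0$.

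\subsection{Decay of the energy and of the interaction}

\begin{lemma}\label{decay}
We have $\delta+q\lesssim t^{-1-a}$.
\end{lemma}

\begin{proof}
The assumptions on $a$ and $\mu$ allow us to choose $1+a<\ell<\ell'<\lim_{t\to\infty}tb(t)$. Let $\mathcal F=t^\ell\delta+\ell't^{\ell-1}V$. By \eqref{keyes}, \eqref{m5} and $tb-\ell'\gtrsim tb$,
\begin{align*}
t^{1-\ell}\mathcal F'&\leq-(\ell'-\ell-o(1))\delta-c(|\alpha|^2+q)-(tb-\ell')\|\pt u\|^2+Cb\|\pt u\|\\
&\leq-c'\Lambda+C'\frac bt.
\end{align*}
Fix a large $T$ and set $\Phi(t)=\int_T^ts^{\ell-1}\Lambda(s)\,ds$. Since $\mathcal F\geq-Ct^{\ell-1}\Lambda^{1/2}$, integration gives
\begin{align}\label{Phi}
\Phi\leq C_1\left(t^{\ell-1-a}+(t^{\ell-1}\Phi')^{\frac12}\right).
\end{align}

Suppose that $\Phi(t)>2C_1(2t)^{\ell-1-a}$ for some $t$. As $\Phi$ is nondecreasing, \eqref{Phi} yields $-(1/\Phi)'\gtrsim t^{1-\ell}$ on $[t,2t]$. Then $\Phi(t)\lesssim t^{\ell-2}\leq t^{\ell-1-a}$. So in every case $\Phi\lesssim t^{\ell-1-a}$, and hence
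\begin{align}\label{ave}
\frac1t\int_t^{2t}\Lambda\lesssim t^{-1-a}.
\end{align}
Since $\delta$ is nonincreasing and $\delta\lesssim\Lambda$, we get $\delta\lesssim t^{-1-a}$. By \eqref{energy},
\begin{align*}
\int_t^{2t}|z'|\lesssim\Big(t\int_t^{2t}\|\pt u\|^2\Big)^{\frac12}\lesssim\left(t^{1+a}\delta(t)\right)^{\frac12}\lesssim1.
\end{align*}
Thus $q$ varies by a bounded factor on $[t,2t]$, and \eqref{ave} gives $q\lesssim t^{-1-a}$.
\end{proof}

\subsection{Estimate of the unstable modes}

\begin{lemma}\label{Lam}
We have $\Lambda\lesssim t^{-1-a}$.
\end{lemma}

\begin{proof}
Write $|\xi|^2=|\xi_+|^2+|\xi_-|^2$. By \eqref{m5} and Lemma \ref{decay}, $\Lambda\lesssim t^{-1-a}+|\xi|^2$. So \eqref{m3} reads
\begin{align*}
\xi_\pm'=\pm\nu\xi_\pm+o(1)|\xi|+O(t^{-1-a}).
\end{align*}
The bounded function $d=|\xi_+|^2-|\xi_-|^2$ then satisfies $d'\geq\nu d-Ct^{-2-2a}$. Integrating $(e^{-\nu t}d)'$ over $[t,\infty)$ gives $d\leq Ct^{-2-2a}$. It follows that
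\begin{align*}
(|\xi_-|^2)'\leq-\nu|\xi_-|^2+Ct^{-2-2a}.
\end{align*}
Hence $|\xi|^2=d+2|\xi_-|^2\lesssim t^{-2-2a}$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{distance}}

\begin{proof}
\textit{Step 1: the center of mass.}
Let $\bar z=\frac1K\sum_kz_k$. By \eqref{energy}, $|\Pi_0|\lesssim\exp(-\int_1^tb)\lesssim t^{-1-a}$. So \eqref{p1} and Lemma \ref{Lam} give $|\bar z'|\lesssim t^{-1-a}$, and $\bar z$ converges. From now on $K\geq2$, and vectors are indexed by $1\leq k\leq K-1$.

\textit{Step 2: the signs.}
We define
\begin{align*}
y_k=\sum_{j>k}(z_j-\bar z)=\frac1K\sum_{i\leq k<j}(z_j-z_i),\qquad M_k=\frac{t^a\Pi_k}{m\lambda}.
\end{align*}
By Lemmas \ref{mom} and \ref{Lam}, and since $r\to\infty$,
\begin{align}\label{ode}
\begin{gathered}
my_k'=\Pi_k+O(t^{-1-a}),\qquad|M|\lesssim t^{\frac{a-1}2},\\
\Pi_k'+b\Pi_k=I_k+o(t^{-1-a}).
\end{gathered}
\end{align}
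Therefore $(t^a\Pi_k)'=t^aI_k-(\mu-at^{a-1})\Pi_k+o(t^{-1})$. If $a=1$, the coefficient in parentheses is $\lambda$. If $a<1$, then $t^{a-1}\Pi_k=o(t^{-1})$. In both cases
\begin{align}\label{yM}
t(y_k+M_k)'=\frac{t^{1+a}I_k}{m\lambda}+o(1).
\end{align}
If $\sigma_{k+1}=\sigma_k$, then $I_k<0$, and \eqref{yM} gives $y_k\leq o(\log t)$. But Lemma \ref{decay} gives $Ky_k\geq r_k\geq\log t-C$. Hence the signs alternate, and $I_k=\kappa e^{-r_k}$ for all $k$.

\textit{Step 3: the distances.}
Let $\mathsf A$ be the symmetric positive definite matrix given by $(\mathsf Ax)_k=2x_k-x_{k-1}-x_{k+1}$, with $x_0=x_K=0$. Then $(\mathsf Ay)_k=r_k$. We set
\begin{gather*}
\gamma_k=\frac{(1+a)k(K-k)}2,\qquad w_k=r_k-(1+a)\log t+\log\frac{m\lambda\gamma_k}\kappa,\\
g_k=\gamma_k(e^{-w_k}-1),\qquad Y=\mathsf A^{-1}w.
\end{gather*}
Then \eqref{law} is equivalent to $w\to0$. Since $(\mathsf A\gamma)_k=1+a$, the vector $Y-y+\gamma\log t$ is constant. The vector $g$ is bounded by Lemma \ref{decay}, and
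\begin{align}\label{gw}
g\cdot w\leq-\frac{c|w|^2}{1+|w|}.
\end{align}
Let a dot denote the derivative in $s=\log t$. We put $D=M$ if $a<1$ and $D=M-\gamma/\lambda$ if $a=1$, and we set $X=Y+D$. Then $D$ is bounded, and \eqref{yM} becomes $\dot X=g+o(1)$.

If $a<1$, then $D\to0$, and $\mathcal G=\frac12X\cdot\mathsf AX$ satisfies
\begin{align*}
\dot{\mathcal G}=g\cdot w+o(1)(1+|w|).
\end{align*}
If $a=1$, then \eqref{ode} gives $\dot Y=\lambda D+o(1)$, and so $\dot D=g-\lambda D+o(1)$. In this case we take
\begin{align*}
\mathcal G=\frac12X\cdot\mathsf AX+\frac12D\cdot\mathsf AD+\frac2\lambda\sum_k\gamma_k(e^{-w_k}-1+w_k).
\end{align*}
The terms $g\cdot\mathsf AD$ cancel in its derivative, and we find
\begin{align*}
\dot{\mathcal G}=g\cdot w-\lambda D\cdot\mathsf AD+o(1)(1+|w|).
\end{align*}

In both cases, \eqref{gw} shows that for every $\eta>0$ there is $c_\eta>0$ such that $\dot{\mathcal G}\leq-c_\eta$ whenever $s$ is large and $\mathcal G\geq\eta$. Since $\mathcal G\geq0$, it follows that $\mathcal G\to0$. Hence $X\to0$ and $D\to0$, so $w=\mathsf A(X-D)\to0$. This proves \eqref{law}.
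\end{proof}

\begin{thebibliography}{99}

\bibitem{A} S. Aryan, \textit{Existence of two-solitary waves with logarithmic distance for the nonlinear Klein-Gordon equation}, Commun. Contemp. Math. \textbf{24} (2022).

\bibitem{BRS1} N. Burq, G. Raugel and W. Schlag, \textit{Long time dynamics for damped Klein-Gordon equations}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017).

\bibitem{BRS2} N. Burq, G. Raugel and W. Schlag, \textit{Long time dynamics for weakly damped nonlinear Klein-Gordon equations}, arXiv:1801.06735.

\bibitem{CEG} A. Cabot, H. Engler and S. Gadat, \textit{On the long time behavior of second order differential equations with asymptotically small dissipation}, Trans. Amer. Math. Soc. \textbf{361} (2009).

\bibitem{C} T. Cazenave, \textit{Uniform estimates for solutions of nonlinear Klein-Gordon equations}, J. Funct. Anal. \textbf{60} (1985).

\bibitem{CH} T. Cazenave and A. Haraux, \textit{An introduction to semilinear evolution equations}, Oxford University Press, 1998.

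\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \textit{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39} (2007).

\bibitem{CD} R. C\^ote and H. Du, \textit{Construction of multi solitary waves with symmetry for the nonlinear damped Klein-Gordon equation}, arXiv:2411.11703.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \textit{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. \textbf{27} (2011).

\bibitem{CMY} R. C\^ote, Y. Martel and X. Yuan, \textit{Long-time asymptotics of the one-dimensional damped nonlinear Klein-Gordon equation}, Arch. Ration. Mech. Anal. \textbf{239} (2021).

\bibitem{CMYZ} R. C\^ote, Y. Martel, X. Yuan and L. Zhao, \textit{Description and classification of 2-solitary waves for nonlinear damped Klein-Gordon equations}, Comm. Math. Phys. \textbf{388} (2021).

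\bibitem{CM} R. C\^ote and C. Mu\~noz, \textit{Multi-solitons for nonlinear Klein-Gordon equations}, Forum Math. Sigma \textbf{2} (2014).

\bibitem{F} E. Feireisl, \textit{Finite energy travelling waves for nonlinear damped wave equations}, Quart. Appl. Math. \textbf{56} (1998).

\bibitem{HJ} A. Haraux and M. A. Jendoubi, \textit{Asymptotics for a second order differential equation with a linear, slowly time-decaying damping term}, Evol. Equ. Control Theory \textbf{2} (2013).

\bibitem{I1} K. Ishizuka, \textit{Long-time asymptotics of the damped nonlinear Klein-Gordon equation with a delta potential}, arXiv preprint, February 2024.

\bibitem{I2} K. Ishizuka, \textit{Long-time asymptotics of $(1,3)$-sign solitary waves for the damped nonlinear Klein-Gordon equation}, arXiv:2602.01205.

\bibitem{I3} K. Ishizuka, \textit{Classification and long-time asymptotics of $(2,2)$-sign solitons for the damped nonlinear Klein-Gordon equation}, arXiv:2609.13207.

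\bibitem{IN} K. Ishizuka and K. Nakanishi, \textit{Global dynamics around 2-solitons for the nonlinear damped Klein-Gordon equations}, Ann. PDE \textbf{9} (2023).

\bibitem{JKL} J. Jendrej, M. Kowalczyk and A. Lawrie, \textit{Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line}, Duke Math. J. \textbf{171} (2022).

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \textit{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. \textbf{30} (2017).

\bibitem{L} P.-L. Lions, \textit{The concentration-compactness principle in the calculus of variations. The locally compact case, I and II}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{1} (1984).

\bibitem{NS} K. Nakanishi and W. Schlag, \textit{Global dynamics above the ground state energy for the focusing nonlinear Klein-Gordon equation}, J. Differential Equations \textbf{250} (2011).

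\end{thebibliography}

\end{document}
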